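\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{The least degree of a point on the modular curve $X(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lema}[prop]{Lemma}
\newtheorem{teo}[prop]{Theorem}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\hat h}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}

\begin{document}
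\maketitle

\begin{abstract}
\noindent Let $E$ be an elliptic curve over a number field $K$ whose $n$-torsion points are all defined over $K$. We prove that $[K:\Q]\gg_\eps n^{2-\eps}$, uniformly in $E$, $K$ and $n$. Curves with complex multiplication show that the exponent is optimal. Thus the least degree of a non-cuspidal point on $X(n)$ is $n^{2+o(1)}$ as $n$ runs through all positive integers.
\end{abstract}

\section{Introduction}

Two thresholds govern the points of low degree on a modular curve. One is the least degree in which the curve has infinitely many points. The other is the least degree in which it has a non-cuspidal point at all.

The first threshold is a matter of geometry. By Abramovich \cite{Ab} and Frey \cite{Fr}, over the field of constants it is comparable to the degree of the map to the $j$-line. For the Atkin--Lehner quotients of $X_0(N)$ one even knows exactly when it is at most $2$. That classification began with \cite{Ba}, continued in \cite{Je,BG,BGK}, and was finished by Bars, Kamel and Schweizer \cite{BKS}.

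Below the first threshold only finitely many points remain, and the harder problem is to decide whether there are any. For $X_1(n)$ this is the subject of the theorems of Mazur \cite{Ma}, Kamienny \cite{Kam}, Merel \cite{Me} and Parent \cite{Pa1}. One expects CM points to have essentially the smallest degree. Hindry and Silverman \cite{HS} asked whether $|E(K)_{\rm tors}|\ll d\log\log d$ for $d=[K:\Q]$, and they proved the bound $O(d\log d)$ for curves with everywhere good reduction.

For the curve $X(n)$, which parametrizes bases of $E[n]$, this predicts that the second threshold is $n^{2+o(1)}$. The Weil pairing gives the lower bound $\varphi(n)$. It has been difficult even to exclude equality here: Merel \cite{Me2} and Merel--Stein \cite{MS} did so for many primes $n$, and \cite{GL} treats curves defined over $\Q$. We prove the predicted exponent at all levels.

\begin{teo}\label{main}
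For every $\eps>0$ there is $c(\eps)>0$ with the following property. If $n\geq1$ and $E$ is an elliptic curve over a number field $K$ with $E[n]\subseteq E(K)$, then
$$[K:\Q]\geq c(\eps)\,n^{2-\eps}.$$
\end{teo}

\begin{rem}
Turcas \cite{Tu} reports an announcement by Alp\"oge, so far without proofs, of Serre's uniformity in degree $d$ for primes $p\gg d^4$. In the situation of Theorem \ref{main} that bound gives $d\gg p^{1/4}$, which is less than the Weil pairing gives.
\end{rem}

The theorem has the following consequences for points on modular curves. Degrees are taken over $\Q$ unless another field is named.

\begin{teo}\label{main2}
\begin{enumerate}
\item The least degree of a non-cuspidal point on $X(n)$ is $n^{2+o(1)}$. In particular, for fixed $\eps>0$ and large $n$, every point of degree at most $n^{1-\eps}$ over $\Q(\zeta_n)$ is a cusp.
\item If $B\subseteq\GL_2(\Z/n)$ is a subgroup, every non-cuspidal point on the quotient curve $X(n)/B$ has degree $\gg_\eps n^{2-\eps}/|B|$.
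\item If $E(K)$ contains $\Z/m\times\Z/mk^2$, then $[K:\Q]\gg_\eps(m^2k)^{1-\eps}$.
\end{enumerate}
\end{teo}

We do not obtain the expected bound for $X_1(n)$, and we have not made $c(\eps)$ explicit.

As in the work of Mazur and Merel, the proof starts from the quotient of rank zero of the Jacobian. We use it through heights, following Dem'janenko and Manin \cite{Man}, Mumford \cite{Mu} and Parent \cite{Pa2}. Let $D$ be the Galois orbit of a point of small degree. A uniform form of Mumford's inequality (Section 3) shows that the pairings of $D$ with its Hecke translates are essentially non-positive, apart from coincidences which we count in Section 5.

In Section 4 we turn the vanishing of a central $L$-value into a family of relations between Hecke correspondences with \emph{positive} coefficients. The construction is modelled on the doubling method \cite{GPR}. The same relations hold for all conductors and all local types, which is why $n$ can be arbitrary. In Section 6 the relations and the signs force a limiting distribution function to be absolutely monotone on an interval. Bernstein's principle \cite{Be}, that such functions are analytic, then gives a contradiction.

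\section{Notation}

The following conventions are in force throughout.
\begin{itemize}
\item[(i)] $Y(n)$ is the moduli curve over $\Q$ of pairs $Q=(E_Q,\phi_Q)$ with $\phi_Q\colon(\Z/n)^2\cong E_Q[n]$, and $X(n)$ is its compactification. For $n\geq3$ it has $\varphi(n)$ geometric components, permuted transitively by the Galois group. Each has degree $\mu(n)=|\SL_2(\Z/n)|/2\asymp n^3$ over the $j$-line. We put $N=n^2$.

\item[(ii)] For a place $v$ of a number field $L$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$. We write $v(a)=-\log|a|_v$ and $w_v=[L_v:\Q_v]/[L:\Q]$. The Weil height of $j(Q)$ is $h(Q)$. An isogeny of degree $m$ changes it by $O(\log 2m)$, see \cite{Paz}.

\item[(iii)] $\cJ/\Q$ is the Jacobian of $X(n)$. The class of $Q$ in $\cJ(\overline\Q)\otimes\R$ is that of $Q$ minus any cusp on the same component. By Manin--Drinfeld it is well defined and compatible with Hecke correspondences. The N\'eron--Tate pairing $\langle\ ,\ \rangle$ is normalized as minus the weighted sum of N\'eron's local pairings \cite{Gr}. Different components are orthogonal. We put $\hh(Q)=\langle Q,Q\rangle$.

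\item[(iv)] $G=\GL_2(\Af)$, $U=\GL_2(\Zh)$, and $U(n)$ is the principal congruence subgroup. For $g\in G$ let $\nu(g)=|\det g|^{-1}\in\Q_{>0}$. A point $Q$ is an elliptic curve up to isogeny with a trivialization $\tau_Q$ of its adelic Tate module, taken modulo $U(n)$. We fix $\tau_Q$ and write $gQ$ for the point given by $g\tau_Q$. Rational scalars act trivially. The points $Q$ and $gQ$ lie on the same component if and only if $\det g\in\Q_{>0}\det U(n)$.

\item[(v)] A \emph{correspondence} is a compactly supported, bi-$U(n)$-invariant function $t\colon G\to\R$. It acts by $tQ=\sum t(g)\,gQ$, and $\deg t=\sum t(g)$, both sums being over the cosets $U(n)g$. The part of $\deg t$ coming from cosets that preserve the components is $\deg^0t$. We identify sets with their characteristic functions.

\item[(vi)] For a prime $\ell\nmid n$, the correspondence $T(\ell^a)$ is given by the matrices in $M_2(\Z_\ell)$ with determinant of valuation $a$, and $S_\ell$ by the scalar $\ell$ at $\ell$. We put $T_\ell^*=S_\ell^{-1}T(\ell)$. On $X(n)$, the operator $S_\ell$ acts as a scalar in $\Zh^\times$.

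\item[(vii)] The differentials of $X(n)_\C$ form the space $\bigoplus\pi^{U(n)}$, where $\pi$ runs over the unitary representations of $G$ attached to newforms $f$ of weight $2$. We write $L(\pi,s)=L(f,s)$, with centre $s=1$.
\end{itemize}

By Kato's theorem \cite[Corollary 14.3]{Ka}, the isogeny factor of $\cJ$ belonging to the $\pi$ with $L(\pi,1)\neq0$ has finitely many rational points. So a convergent series of correspondences that vanishes on every $\pi$ with $L(\pi,1)=0$ annihilates $\cJ(\Q)\otimes\R$. If it vanishes on every $\pi$, it annihilates $\cJ(\overline\Q)\otimes\R$.

\section{Heights of points on $X(n)$}

In Sections 3 and 4 we assume $12\mid n$. Implied constants are absolute unless stated otherwise.

\subsection{Local intersection numbers}

Let $Q\neq Q'$ be non-cuspidal points on one component, defined over a number field $L$. For every place $v$ of $L$ we define a number $G_v(Q,Q')$ whose bilinear extension to disjoint divisors of degree zero is N\'eron's local pairing.

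We use the model of the component over $\Z[\zeta_n]$ constructed in \cite[Chapters 10 and 13]{KM}. It is regular, finite over the $j$-line, and smooth outside $n$. Its completion along a cusp is $\Z[\zeta_n][[q^{1/n}]]$. Let $n=\ell^kn'$ with $k\geq1$ and $\ell\nmid n'$. The geometric fibre at $\ell$ is reduced, and has $s=\ell^k+\ell^{k-1}$ components $C_i$, permuted transitively by $\SL_2(\Z/n)$. Each of them contains all the $(\ell-1)|\SL_2(\Z/n')|/24$ supersingular points.

The base change of this model to the integers of $L$ is normal. On it we use Mumford's intersection numbers, which are non-negative for distinct prime divisors. We scale them so that $(\operatorname{div}f\cdot Q)_v=v(f(Q))$, and we scale the $C_i$ so that $\delta_Q=((Q\cdot C_i)_v)_i$ is a probability vector. Let $\cL^+$ be the pseudo-inverse of the matrix $\cL=-(C_i\cdot C_{i'})$, and put
$$G_v(Q,Q')=(Q\cdot Q')_v+\delta_Q^{t}\cL^+\delta_{Q'}.$$
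For finite $v\nmid n$ the second term is absent.

At an archimedean place the component is $\Gamma(n)\backslash\mathbb H$, of area $V=\pi\mu(n)/3$. Let $\cK_t$ be its heat kernel, and put
$$G_v(z,w)=2\pi\int_0^\infty\bigl(\cK_t(z,w)-1/V\bigr)\,dt.$$
This function is square integrable in $z$, has the singularity $-\log|z-w|$, and has constant Laplacian elsewhere. A square integrable harmonic function extends across the cusps, so we do obtain N\'eron's pairing. Write $\rho(z,w)$ for the distance on $\Gamma(n)\backslash\mathbb H$, and
$$Y_z=\max\bigl(1,\max_{\gamma\in\SL_2(\Z)}\operatorname{Im}\gamma z\bigr)\ll1+\log^+|j(z)|.$$

\begin{lema}\label{local}
\begin{itemize}
\item[(a)] If $v\mid\ell\mid n$, then $-O(n^{-3}\log\ell)\leq G_v(Q,Q')-(Q\cdot Q')_v\leq\log\ell$.
\item[(b)] If $v$ is archimedean, then
$$-O\Bigl(\frac{\log(nY_zY_w)}{n^3}\Bigr)\leq G_v(z,w)\leq O\Bigl(1+\frac{Y_z+Y_w}{n}+\log^+\frac1{\rho(z,w)}\Bigr).$$
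\end{itemize}
\end{lema}

\begin{proof}
(a) Let $c$ be the number of supersingular points multiplied by $\varphi(\ell^k)/\log\ell$. Then $C_i\cdot C_{i'}\geq c$ for $i\neq i'$. Hence $\cL=c(s\mathbf I-\mathbf J)+\cL'$, where $\mathbf J$ is the matrix of ones and $\cL'$ is the Laplacian of a graph with non-negative weights. It follows that
$$\cL^+=(cs\mathbf I+\cL')^{-1}-\mathbf J/(cs^2).$$
The first matrix on the right has non-negative entries and row sums $1/(cs)\leq\log\ell$. Finally $cs^2\gg n^3/\log\ell$.

(b) Traces in $\Gamma(n)$ are congruent to $2$ modulo $n^2$. So a non-trivial element that moves $w$ by at most $1$ is parabolic, and belongs to the unique cusp at which $w$ has imaginary part greater than $1$. Therefore the points of the orbit of $w$ in any ball of radius $1/2$ lie on a horocycle with spacing $n/Y_w$. There are $O(1+Y_w/n)$ of them.

The heat kernel $p_t$ of $\mathbb H$ satisfies $p_1(r)\ll e^{-r^2/5}$ and $\int_0^1p_t(r)\,dt\ll\log^+(1/r)+e^{-r^2/5}$. Summing over the orbit gives
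$$\cK_1(w,w)\ll1+\frac{Y_w}n,\qquad\int_0^1\cK_t(z,w)\,dt\ll1+\frac{Y_w}n+\log^+\frac1{\rho(z,w)}.$$
For $t\geq1$, Selberg's bound $\lambda_1\geq3/16$ \cite{Se} gives
$$|\cK_t(z,w)-1/V|\leq e^{-3(t-1)/16}\,\cK_1(z,z)^{1/2}\cK_1(w,w)^{1/2}.$$
The upper bound follows. For the lower bound use $\cK_t\geq0$ for $t$ up to a large multiple of $\log(nY_zY_w)$, and the last inequality from there on.
\end{proof}

\subsection{A uniform Mumford inequality}

Put $i(Q,Q')=\sum_vw_vG_v(Q,Q')$ and $H=h(Q)+h(Q')+\log n$.

\begin{prop}\label{mumford}
For distinct non-cuspidal points on one component we have $\langle Q,Q'\rangle=-i(Q,Q')+O(H/n^3)$ and
$$\langle Q,Q'\rangle\leq O(H/n^3).$$
\end{prop}

\begin{proof}
Lemma \ref{local} gives $i(Q,Q')\geq-O(H/n^3)$, so the second assertion follows from the first.

Choose distinct $c,c'\in\{1,2,3,4\}$ different from $j(Q)$ and $j(Q')$. On the given component let $\xi=j^*(c)/\mu(n)$ and $\xi'=j^*(c')/\mu(n)$. These are linearly equivalent to a cuspidal divisor of degree one. Hence
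$$\langle Q,Q'\rangle=-i(Q,Q')+i(Q,\xi')+i(\xi,Q')-i(\xi,\xi').$$
The last three values of $i$ are at least $-O(H/n^3)$. To bound them above it suffices to prove that $i(Q,j^*(c'))\leq h(Q)+O(1)$.

At a finite place, $j^*(c')$ meets all the $C_i$ equally. So the projection formula gives
$$G_v(Q,j^*(c'))=\log^+|j(Q)|_v-\log|j(Q)-c'|_v.$$
At an archimedean place, $G_v(z,j^*(c'))$ is the Green function of the same kind for $\SL_2(\Z)$. Comparing Laplacians, it equals $-\log\bigl(|j(z)-c'|\,|\Delta(z)|\operatorname{Im}(z)^6\bigr)$ up to a constant depending only on $c'$. It is therefore at most $\log^+|j(z)|-\log|j(z)-c'|+O(1)$. Now apply the product formula.
\end{proof}

For certain isogenous pairs we can also bound $i(Q,Q')$ from above.

\begin{lema}\label{linked}
Let $Q\neq Q'$ be as above. Suppose that there are isogenies $\alpha\colon E_Q\to E''$ and $\alpha'\colon E_{Q'}\to E''$, of degrees $m,m'<n^2/5$, with $\alpha\phi_Q=\alpha'\phi_{Q'}$. Then
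$$i(Q,Q')\leq O\bigl(H/n+\log(nH)\bigr).$$
\end{lema}

\begin{proof}
\emph{Places of good reduction.} Let $\varpi$ have maximal valuation such that $Q\equiv Q'\bmod\varpi$. Choose a regular function $f$ on the affine model with $v(f(Q)-f(Q'))=v(\varpi)$. The divisor of $f-f(Q)$ shows that $(Q\cdot Q')_v\leq v(\varpi)$. We claim that $v(\varpi)\leq v(nmm')$. Suppose not.

Let $M\in\{n,m\}$. On an elliptic scheme, the intersection numbers of one $M$-torsion section with all the others add up to $v(M)<v(\varpi)$. It follows that a relative effective divisor modulo $\varpi$ containing $k$ distinct $M$-torsion sections has degree at least $k$. Indeed, in a residue disc the divisor is cut out by a monic polynomial $p$, say of degree $e$. If $p$ vanished modulo $\varpi$ at the parameters $t_0,\dots,t_e$ of $e+1$ such sections, this would contradict
$$1=\sum_a\frac{p(t_a)}{\prod_{b\neq a}(t_a-t_b)}.$$

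Modulo $\varpi$, identify $E_Q$ with $E_{Q'}$. The homomorphism $\alpha-\alpha'$ has degree less than $n^2$ and kills $n^2$ torsion sections, so it is zero. Thus $m=m'$, and the dual isogenies agree modulo $\varpi$. By the previous paragraph their kernels in $E''[m]$ are equal. We obtain an isomorphism $E_Q\to E_{Q'}$ lifting the identification. It respects the level structures, because distinct $n$-torsion sections are distinct modulo $\varpi$. So $Q=Q'$, and the claim is proved.

\emph{Places of multiplicative reduction.} We have $(Q\cdot Q')_v=0$ unless both points reduce to the same cusp. In that case $(Q\cdot Q')_v=v(t-t')$, where $t^n=q$ and $t'^n=q'$ are the Tate parameters. The isogeny gives $q^a=q'^b$ with $ab=mm'$. Either $v(t)\neq v(t')$, or $a=b$ and $t/t'$ is a non-trivial $na$-th root of unity. In both cases
$$(Q\cdot Q')_v\leq\tfrac1n\log^+|j(Q)|_v+v(nmm').$$

\emph{Archimedean places.} Suppose that $Q,Q'$ are represented by $z,w\in\mathbb H$ at distance $\rho\leq1$. On homology, $\alpha$ and $\alpha'$ are given by integer matrices $A\equiv A'\bmod n$. The matrix $\gamma=A'^{-1}A$ carries the complex structure $z$ to $w$, so $|\tr\gamma|\leq3\sqrt{m/m'}$. Hence
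$$\det(A-A')=m+m'-m'\tr\gamma$$
has absolute value less than $n^2$. It is divisible by $n^2$, so it is zero. The integer matrix $m'\gamma$ therefore has eigenvalues $m$ and $m'$, and is triangular in a suitable basis of $\Z^2$. It is not scalar, since $z\neq w$. If $m\neq m'$ then $\rho\geq|\log(m/m')|$. If $m=m'$ then $\gamma$ is a translation by at least $1/m$. In both cases $\rho\gg1/(n^2Y_z)$.

Now sum over all places, using Lemma \ref{local} and the concavity of the logarithm.
\end{proof}

\subsection{Lower bounds for the heights}

\begin{lema}\label{canonical}
There is an absolute multiple $n_0$ of $12$ such that, if $n_0\mid n$, every non-cuspidal point $P$ of $X(n)$ satisfies $\hh(P)\geq h(P)/20-O(\log n)$.
\end{lema}

\begin{proof}
Take $n_0\geq24$. Let $f$ be the projection from the component of $P$ to a component of $X(n_0)$, of genus $g_0$. We have $2g_0/\mu(n_0)>1/6-1/n_0\geq1/8$. So the comparison of heights on the fixed curve $X(n_0)$ gives
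$$\langle P,f^*fP\rangle=\hh(fP)\geq h(P)/10-O_{n_0}(1).$$
The fibre $f^*fP$ is reduced and has at most $n^3/\mu(n_0)$ points. By Proposition \ref{mumford}, those other than $P$ contribute at most $O((h(P)+\log n)/\mu(n_0))$, with a constant independent of $n_0$. Choose $n_0$ large.
\end{proof}

\begin{lema}\label{large}
If $P\in Y(n)$ has degree $d$ and $j(P)$ is not integral, then
$$h(P)+\log n\gg n^3/d.$$
\end{lema}

\begin{proof}
We adapt the averaging arguments of Elkies \cite[VI.5]{La} and of \cite{HS}. Let $\lambda_v$ be the N\'eron local heights of $E=E_P$ over $\Q(P)$, normalized as in \cite[Chapter VI]{Si}. The curve has good or split multiplicative reduction everywhere. At good places $\lambda_v\geq0$. At a multiplicative place there is a surjection $r_v\colon E[n]\to\frac1n\Z/\Z$ with
$$\lambda_v(a)\geq\log|j|_v\sum_{k\neq0}\frac{e^{2\pi ikr_v(a)}}{4\pi^2k^2}.$$
Fix a multiplicative place $v_0$. The function $\theta(a)=1+\cos2\pi r_{v_0}(a)$ on $E[n]$ is non-negative and has non-negative Fourier transform. Put $\Lambda_v=\sum_{a\neq0}\theta(a)\lambda_v(a)$, so that $\sum_vw_v\Lambda_v=0$. Adding and subtracting the term $a=0$, we find $\Lambda_v\geq-\frac16\log^+|j|_v$ at all finite places, and
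$$\Lambda_{v_0}\geq\Bigl(\frac{n^2}{4\pi^2}-\frac16\Bigr)\log|j|_{v_0}.$$

At an archimedean place with reduced period ratio $z$, we have $\lambda_v=\sum_{\chi\neq1}c_\chi\chi$. Here the $c_\chi$ are the numbers $\operatorname{Im}z/(2\pi|kz+l|^2)$ with $(k,l)\neq(0,0)$. Put $\lambda_{v,t}=\sum c_\chi e^{-t/c_\chi}\chi$ and $t=n^{-2}$. Positivity of the heat kernel gives $\lambda_v\geq\lambda_{v,t}-t$. Also $\lambda_{v,t}(0)\ll\operatorname{Im}z+\log n$. As before, $\Lambda_v\geq-O(\log^+|j|_v+\log n)$.

Finally $n$ divides the order of $j$ at $v_0$, so $w_{v_0}\log|j|_{v_0}\geq(n\log2)/d$. Summing over $v$ gives the result.
\end{proof}

\section{Positive relations between Hecke correspondences}

\subsection{The correspondences $W(m,m')$}

Let $\Phi(x,x')$ be $1$ if $x,x'\in M_2(\Zh)$ and $x\equiv x'\bmod n$, and $0$ otherwise. For positive integers $m,m'$ define the subset
$$W(m,m')=\{x'^{-1}x:\ \Phi(x,x')=1,\ \nu(x)=m,\ \nu(x')=m'\}$$
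of $G$. It is a product of local sets. At a prime $\ell\nmid n$ with $a=\ord_\ell m$ and $b=\ord_\ell m'$, elementary divisors show that its factor is $S_\ell^{-b}T(\ell^{a+b})$.

If $g\in W(m,m')$, then $x$ and $x'$ define isogenies of degrees $m$ and $m'$ from $E_Q$ and $E_{gQ}$ to a common curve. They agree on the level structures, as in Lemma \ref{linked}.

\begin{lema}\label{degrees}
For every $\delta>0$,
$$\deg W(m,m')\ll_\delta(nmm')^\delta\,mm'\gcd(m,m',n),\qquad\deg^0W(m,m')\ll_\delta(nmm')^\delta\,mm'.$$
The set $W(m,m')$ is empty unless $\gcd(m,n)=\gcd(m',n)$, and $\deg^0W(m,m')=0$ unless $m\equiv m'\bmod n$.
\end{lema}

\begin{proof}
For each class $Ux$ fix a representative with $\det x=m$. We must count the classes $x'U(n)$ with $x'\equiv x\bmod n$. Write $\det x'=m'u$ with $u\in\Zh^\times$. Then $m'u\equiv m\bmod n$. This forces $\gcd(m,n)=\gcd(m',n)$, and leaves at most $\gcd(m,m',n)$ classes of $u$ modulo $n$. Only $u\equiv1$ contributes to $\deg^0$. So it suffices to bound the count for one fixed $u$.

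The matrices of determinant $m'u$ and content $c'$ form one double coset of $\SL_2(\Zh)$. They give at most $\sigma(m'/c'^2)\,|\SL_2(\Z/n)|$ classes, where $\sigma$ is the sum of divisors. These classes are equidistributed over their residues modulo $n$. Put $s=\gcd(c',n)$. There are at least $\varphi(n/s)(n/s)^2$ such residues, as one sees by counting matrices $x'/c'$ whose first entry is a unit.

There are at most $\sigma(m/c^2)$ classes $Ux$ of content $c$, and $x\equiv x'$ forces $\gcd(c,n)=s$. So each pair $(c,c')$ contributes $\ll_\delta(nmm')^\delta mm's^3/(cc')^2$. Since $s^3\leq(cc')^2$, $c\mid m$ and $c'\mid m'$, the divisor bound finishes the proof.
\end{proof}

In particular, for $MM'\leq N^3$,
\begin{equation}\label{degsum}
\sum_{m\leq M,\ m'\leq M'}\frac{\deg W(m,m')}{mm'}\leq MM'N^{o(1)}.
\end{equation}

\subsection{The two relations}

For $r>0$ put
$$\omega_0(r)=\sum_{k\geq1}k(kr-2)e^{-kr}=-\frac1r\frac d{dr}\Bigl(\frac{r}{2\sinh(r/2)}\Bigr)^2,\qquad\omega_1(r)=\frac r{e^r-1}.$$
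Both functions are positive and asymptotic to $re^{-r}$ at infinity. They tend to $1/6$ and $1$ at the origin. Hence $\omega_1\ll\omega_0$. Moreover $\omega_1$ is decreasing.

\begin{prop}\label{relations}
Let $y,y'>0$ with $yy'=1/N$, and write $r=2\pi(my+m'y')$. Then
\begin{align}
\sum_{m,m'\geq1}\omega_0(r)\,W(m,m')&=0\quad\text{on }\cJ(\overline\Q)\otimes\R,\label{relA}\\
\sum_{m,m'\geq1}\omega_1(r)\,\frac{W(m,m')}{mm'}&=0\quad\text{on }\cJ(\Q)\otimes\R.\label{relB}
\end{align}
\end{prop}

\begin{proof}
Fix one of the representations $\pi$. Let $\psi$ be a character of $\Af$ with kernel $\Zh$. For a Schwartz function $\phi$ on $M_2(\Af)$, let $\hat\phi$ be its Fourier transform with respect to $\psi(\tr xx')$. Put
$$Z(\phi,s)=\int_G\phi(x)\pi(x)\nu(x)^{-s}dx.$$
A check on a symbol will mean that $\pi(x)$ is replaced by $\pi(x^{-1})$. By Godement--Jacquet \cite[Theorems 3.3 and 13.8]{GJ}, $Z(\phi,s)/L(\pi,s)$ is a finite Dirichlet series. Furthermore $\Lambda(\phi,s)=(2\pi)^{-s}\Gamma(s)Z(\phi,s)$ is entire, bounded in vertical strips, and satisfies $\Lambda(\phi,s)=-\check\Lambda(\hat\phi,2-s)$.

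Let $k_0(m,y)=ye^{-2\pi my}$ and $k_1(m,y)=m^{-1}e^{-2\pi my}$, and put
$$\Theta_i(\phi,y)=\int_G\phi(x)\pi(x)k_i(\nu(x),y)\,dx.$$
Mellin inversion, followed by integration in $y$, gives
$$\Theta_0(\phi,y)=-\check\Theta_0(\hat\phi,1/y),\qquad\Theta_1(\phi,y)=Z(\phi,1)+\check\Theta_1(\hat\phi,1/y).$$
From now on let $i=0$, or let $i=1$ and $L(\pi,1)=0$. In both cases $\Theta_i(\phi,y)=\pm\check\Theta_i(\hat\phi,1/y)$.

For $\xi\in M_2(\Z/n)$ let $\phi_\xi$ be the characteristic function of $\xi+nM_2(\Zh)$. Then $\hat\phi_\xi(x)=n^{-4}\psi(\tr\xi x)$ on $n^{-1}M_2(\Zh)$, and $\hat\phi_\xi=0$ elsewhere. Therefore
$$\sum_\xi\phi_\xi(x)\phi_\xi(x')=\Phi(x,x'),\qquad\sum_\xi\hat\phi_\xi(x)\overline{\hat\phi_\xi(x')}=N^{-2}\Phi(nx,nx').$$
For arbitrary $y,y'>0$ put $\Xi(y,y')=\sum_\xi\Theta_i(\phi_\xi,y')^*\Theta_i(\phi_\xi,y)$. Apply the functional equation to both factors, and use $k_i(m/N,y)=Nk_i(m,y/N)$. We get two expressions:
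\begin{align*}
\Xi(y,y')&=\iint\Phi(x,x')\,\pi(x'^{-1}x)\,k_i(\nu(x),y)\,k_i(\nu(x'),y')\,dx\,dx'\\
&=\iint\Phi(x,x')\,\pi(xx'^{-1})\,k_i\Bigl(\nu(x),\frac1{Ny'}\Bigr)k_i\Bigl(\nu(x'),\frac1{Ny}\Bigr)dx\,dx'.
\end{align*}

Let $R(m,m')(g)$ be the number of cosets $Ux'$ with $\Phi(x'g,x')=1$, $\nu(x'g)=m$ and $\nu(x')=m'$. Up to a constant factor, the first expression is
$$\Xi(y,y')=\sum_{m,m'}\pi(R(m,m'))\,k_i(m,y)\,k_i(m',y').$$
In the second expression $R(m,m')(g)$ is replaced by $R(m,m')(g^t)$. These two functions coincide. Indeed, $R(m,m')$ is invariant under conjugation by $U$, and $g^t$ is conjugate to $g$ under $U$. To see the latter, write a non-scalar $g_\ell$ as $a+bg_0$ with $g_0$ integral and non-scalar modulo $\ell$; then $g_0$ and $g_0^t$ are conjugate to the same companion matrix. We conclude that
$$\Xi(y,y')=\Xi\bigl(1/(Ny'),\,1/(Ny)\bigr).$$

If $yy'=1/N$, the function $\lambda\mapsto\Xi(\lambda y,\lambda y')$ is thus invariant under $\lambda\mapsto1/\lambda$. Its derivative at $\lambda=1$ vanishes. For $i=0$ and $i=1$ this says, respectively, that
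$$\sum(r-2)e^{-r}R(m,m')\qquad\text{and}\qquad\sum re^{-r}\frac{R(m,m')}{mm'}$$
vanish on $\pi$.

It remains to pass from $R$ to $W$. For fixed $g$, the condition $\Phi(x'g,x')=1$ says that the rows of $x'$ lie in the lattice $\{a\in\Zh^2:a(g-1)\in n\Zh^2\}$. The cosets $Ux'$ correspond to its sublattices, and there are $\sigma(e)$ sublattices of index $e$. Hence
$$R(m,m')=\sum_{k\mid\gcd(m,m')}k\,W(m/k,m'/k).$$
Substituting this gives the series in \eqref{relA} and \eqref{relB}. The last paragraph of Section 2 completes the proof.
\end{proof}

\subsection{Distinct points are almost orthogonal}

The next statement is an arithmetic counterpart of the repulsion from the diagonal found by Hwang and To \cite{HT}.

\begin{prop}\label{pair}
For distinct non-cuspidal points $Q,Q'$ on one component, and $n\to\infty$,
$$-\langle Q,Q'\rangle\leq n^{-1+o(1)}\bigl(H+\hh(Q')\bigr)+O(\log(nH)).$$
\end{prop}

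\begin{proof}
Suppose first that $gQ=Q'$ for some $g\in W(m,m')$ with $m,m'\leq n(\log n)^2$. Then Lemma \ref{linked} and Proposition \ref{mumford} give the result.

Otherwise apply \eqref{relA} with $y=y'=1/n$ to $Q$, and pair with $Q'$. The identity coset lies in every $W(m,m)$. It contributes $\langle Q,Q'\rangle$ with the coefficient $\sum_m\omega_0(4\pi m/n)\gg n$. The cosets with $gQ=Q'$ have $r>(\log n)^2$, so they contribute $o(\hh(Q'))$. Every other coset in $W(m,m')$ contributes $0$ if it changes the component. If it does not, it contributes at most $O(\omega_0(r)(H+\log mm')/n^3)$, by Proposition \ref{mumford}. By Lemma \ref{degrees} the total of these is
$$\ll_\delta\frac H{n^3}\sum_{m\equiv m'\bmod n}(nmm')^\delta\,mm'\,\omega_0\Bigl(\frac{2\pi(m+m')}n\Bigr)\ll_\delta n^{3\delta}H.$$
Dividing by the coefficient of the identity gives the claim.
\end{proof}

\section{Selecting a minimal counterexample}

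Suppose that Theorem \ref{main} is false. Then there are $0<\eps<1/10$ and a sequence of points $P\in Y(n)$ whose degrees $d$ satisfy $d/n^{2-2\eps}\to0$. All asymptotic notation now refers to this sequence, and constants may depend on $\eps$.

At the cost of a factor $n_0^4$ in $d$, we may assume that $n_0\mid n$. If $j(P)$ were integral, then $E_P$ would have good reduction everywhere, and \cite{HS} would give $n^2\ll d\log d$. So we may assume that $j(P)$ is not integral. The same then holds for all curves isogenous to $E_P$, and none of them has CM.

Among all points of all levels $n'$ with $n_0\mid n'\mid n$ whose curve is isogenous to $E_P$, choose one for which the degree divided by $n'^{\,2-2\eps}$ is minimal. Rename it $P$, its level $n$ and its degree $d$. We still have $n\to\infty$ and
$$d\leq N^{1-\eps}.$$
For every $r\mid n$, minimality gives
\begin{equation}\label{minimal}
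\deg P'\geq n_0^{-4}\,d\,r^{-2+2\eps}\quad\text{for all }P'\in Y(n/r)\text{ with }E_{P'}\text{ isogenous to }E_P.
\end{equation}

We next use Elkies' description of an isogeny class \cite{El}. The curves isogenous to $E_P$ are the vertices of a restricted product of trees, one for each prime $\ell$. The group $\mathcal G$ of Galois automorphisms preserving the isogeny class acts on each tree by isometries. The orbit of $E_P$ in a tree is finite, so it has a centre, which is a vertex or an edge.

Let $D$ be the Galois orbit of $P$. For $n'\mid n$ and $Q\in D$ define $\beta_{n'}(Q)\in Y(n')$ as follows. At every $\ell\nmid n'$ move $E_Q$ to the nearest vertex of the centre, and transport the level $n'$ structure along the cyclic isogeny from the new curve to $E_Q$. The map $\beta_{n'}$ is Galois equivariant. So we may replace $P$ by $\beta_n(P)$. After that, for each $\ell\nmid n$ the orbit of $E_P$ in the tree is one vertex or the two ends of an edge.

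For $\sigma\in\mathcal G$ let $a(\sigma)$ be the product of the primes $\ell\nmid n$ at which $\sigma$ moves $E_P$. This defines a homomorphism $\mathcal G\to\Q^\times/\Q^{\times2}$ whose image has at most $d$ elements. Let $\cP$ be the set of primes that divide $n$ or some $a(\sigma)\leq N^3$. These values $a(\sigma)$ lie in a group generated by at most $\log_2d$ of them. Hence $|\cP|\ll(\log n)^2$.

For a correspondence $t$ we count coincidences by
$$\iota(t)=\sum_{U(n)g:\ gP\in D}t(g).$$

\begin{lema}\label{coincide}
Let $z\in\Zh^\times$, and let $e\leq N$ be square-free with no prime factor in $\cP$. Then
$$\sum_{mm'\leq N^2}\frac{\iota(zW(m,em'))}{(mm')^{1-\eps}}\leq e^{-1+\eps}N^{o(1)}.$$
\end{lema}

\begin{proof}
Let $mm'\leq N^3$ and $r=\gcd(m,m',n)$. We first show that
\begin{equation}\label{single}
\iota(zW(m,m'))\leq r^{2-2\eps}N^{o(1)}.
\end{equation}
Let $g=zx'^{-1}x\in zW(m,m')$ with $gP\in D$. The point $gP$ has Tate module $g^{-1}\Zh^2$.

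At a prime $\ell\mid n/r$ we have $\ord_\ell m'=\ord_\ell r$ by Lemma \ref{degrees}. So $x'^{-1}x=1+x'^{-1}(x-x')$ is congruent to $1$ modulo $n/r$ at $\ell$. At these primes, the lattice and the level $n/r$ structure of $gP$ do not depend on $g$.

At any other prime put $b=\ord_\ell(mm')$. The lattice of $gP$ lies between $\ell^b\Z_\ell^2$ and $\ell^{-b}\Z_\ell^2$. The map $\beta_{n/r}$ replaces it by its largest sublattice in the class of the nearest central vertex. The result is independent of $g$ if $b=0$, and in general there are at most $2(2b+1)$ possibilities.

Thus $\beta_{n/r}(gP)$ takes $N^{o(1)}$ values. By \eqref{minimal}, each value has at most $n_0^4r^{2-2\eps}$ preimages in $D$. Since $E_P$ has no CM and $\nu(g)$ is fixed, the point $gP$ determines $U(n)g$ up to sign. This proves \eqref{single}.

If $gP=\sigma P$, then $a(\sigma)\mid mm'$, and every $\ell\nmid n$ with $\ord_\ell(mm')$ odd divides $a(\sigma)$. So $\iota(zW(m,m'))=0$ unless $mm'=ab^2$ with $a$ square-free and composed of primes in $\cP$. In that case $r\mid\gcd(b,n)$.

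Apply all this with $em'$ in place of $m'$. Then $e\mid b$, and the sum in the lemma is at most
$$N^{o(1)}e^{1-\eps}\prod_{\ell\in\cP}(1+\ell^{-1+\eps})\sum_{e\mid b}\Bigl(\frac{\gcd(b,n)}b\Bigr)^{2-2\eps}.$$
The product is $\exp O((\log n)^{2\eps})=N^{o(1)}$. The last sum is at most $e^{-2+2\eps}N^{o(1)}$.
\end{proof}

\section{Discarding the counterexample}

\subsection{A positive functional}

Lemmas \ref{large} and \ref{canonical} give $h(P)\geq n$ and $\hh(P)\gg h(P)$ for large $n$. For a correspondence $t$ put
$$F(t)=\frac{\langle tP,D\rangle}{\hh(P)}=\frac{\langle tD,D\rangle}{d\,\hh(P)}.$$
The class of $D$ is rational. So $F$ vanishes on every multiple of the series \eqref{relA} and \eqref{relB}.

Each component contains $d/\varphi(n)$ points of $D$. Let $g\in zW(m,m')$ with $z\in\Zh^\times$ and $mm'\leq N^3$. Then $h(gP)\ll h(P)$. Propositions \ref{mumford} and \ref{pair} give
$$-N^{-\eps+o(1)}\leq\frac1{\hh(P)}\sum_{Q\in D,\ Q\neq gP}\langle gP,Q\rangle\leq\eta,$$
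with a number $\eta=N^{-1-\eps+o(1)}$ independent of $g$. Define a linear functional $A$ by
$$F(t)=\iota(t)+\eta\deg t-A(t).$$
For every $t\geq0$ supported on such elements $g$ we obtain
\begin{equation}\label{positive}
0\leq A(t)\leq N^{-\eps+o(1)}\deg t.
\end{equation}

For any $t\geq0$ we also have $|F(t)|\leq d\deg t$. Hence, in all series below, the terms with $r>(\log N)^2$ contribute $O(N^{-10})$ to $F$. We omit them, so that \eqref{positive} and Lemma \ref{coincide} always apply.

\subsection{The limit measures}

Put $\kappa=\eps/2$ and $s_k=\kappa/(10k)$. For each $k\leq k_0=\lfloor(\log\log N)^{1/3}\rfloor$, choose a set $J_k$ of $k$ primes in $[N^{s_k},2N^{s_k}]$ outside $\cP$. We number the elements of $J_k$, so that a subset $I\subseteq J_k$ can be held fixed as $N\to\infty$. Write $\ell_I=\prod_{\ell\in I}\ell$ and $T_I^*=\prod_{\ell\in I}T_\ell^*$. Note that $\ell_I\leq N^{\eps/20+o(1)}$.

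Let $\Sigma$ be the union of the $J_k$, and put
$$\Omega=\sum_{(e_\ell)\in\Z^\Sigma}\ \prod_{\ell\in\Sigma}(1-1/k_0)^{|e_\ell|}S_\ell^{e_\ell}.$$
We regard $\Omega$ as a non-negative function on $(\Z/n)^\times$. It has $\Omega(1)\geq1$ and total mass $N^{o(1)}$. For $\ell\in\Sigma$ it satisfies
\begin{equation}\label{folner}
S_\ell^{-1}\Omega=(1+o(1))\,\Omega\quad\text{pointwise, uniformly.}
\end{equation}

Let $\mathcal T$ be the triangle $u,u'\geq0$, $u+u'\leq1-\kappa$. Define non-negative measures on $\mathcal T$ by
$$\mu_I=\frac1{\mathcal M}\sum_{mm'\leq N^{1-\kappa}}\frac{A(\Omega W(m,\ell_Im'))}{mm'}\ \delta_{(\log_Nm,\ \log_Nm')}.$$
Define $\iota_I$ in the same way with $\iota$ in place of $A$. The constant $\mathcal M$ is chosen so that $\iota_\emptyset$ has mass one. The term $m=m'=1$ shows that $\mathcal M\geq1$.

By Lemma \ref{coincide}, $\iota_\emptyset\to\delta_{(0,0)}$ and $\iota_I\to0$ for $I\neq\emptyset$. By \eqref{positive} and \eqref{degsum},
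\begin{equation}\label{noatom}
\mu_\emptyset(u+u'\leq\eps/2)\longrightarrow0.
\end{equation}

\begin{prop}\label{limit}
After passing to a subsequence, every $\mu_I$ converges weakly to a finite measure, again denoted by $\mu_I$. Put $\sigma_\emptyset=\delta_{(0,0)}-\mu_\emptyset$, and $\sigma_I=-\mu_I$ for $I\neq\emptyset$. Let $F_I(x,x')=\sigma_I(u\leq x,\ u'\leq x')$. Then for $J\subseteq J_k$ and almost all $x\in\R$,
\begin{equation}\label{limrel}
\sum_{I\subseteq J}\ \sum_{a+b=|J\setminus I|}\binom{a+b}a F_I(x-as_k,\ 1-x-bs_k)=0.
\end{equation}
\end{prop}

\begin{proof}
Fix $0<x<1$, and put $y=N^{-x}$ and $y'=N^{x-1}$. For $\ell\nmid n$ the Hecke relation reads
\begin{equation}\label{hecke}
T_\ell^*\cdot S_\ell^{-b}T(\ell^{a+b})=S_\ell^{-b-1}T(\ell^{a+b+1})+\ell S_\ell^{-b}T(\ell^{a+b-1}),
\end{equation}
where $T(\ell^{-1})=0$.

\emph{Step 1: the terms outside the triangle.} By \eqref{hecke},
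$$W(m,\ell_Im')\leq T_I^*W(m,m')\ll_k\ell_IW(m,\ell_Im').$$
Multiply \eqref{relA} by $zT_I^*$ with $z\in\Zh^\times$, and apply $F$. Using \eqref{positive}, Lemma \ref{coincide} and \eqref{degsum} we get
$$\sum\omega_0(r)A(zW(m,\ell_Im'))\ll_k1+\ell_I\sum\omega_0(r)(\iota+\eta\deg)(zW(m,\ell_Im'))\leq\ell_I^3N^{1-\eps+o(1)}.$$
Now consider the series
$$\cW_I(y,y')=\sum_{m,m'}\omega_1(r)\frac{W(m,\ell_Im')}{mm'}$$
and the three parts of $F(z\Omega\cW_I(y,y'))$. Since $\omega_1\ll\omega_0$, the terms with $mm'>N^{1-\kappa}$ contribute at most $\ell_I^3N^{\kappa-\eps+o(1)}=o(1)$ to the $A$-part. They contribute $o(1)$ to the $\iota$-part, by Lemma \ref{coincide}. The whole of the $\eta\deg$-part is at most $\eta\,\ell_I^2N^{1+o(1)}=o(1)$. As $\omega_1$ is decreasing, these bounds persist if $y$ and $y'$ are increased.

Let $z$ be a product of at most $k$ of the $S_\ell^{-1}$ with $\ell\in\Sigma$. Let $y_1\geq y$ and $y_1'\geq y'$, and put $\omega=\omega_1(2\pi(N^uy_1+N^{u'}y_1'))$. With \eqref{folner} we conclude that
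\begin{equation}\label{approx}
\frac{F(z\Omega\cW_I(y_1,y_1'))}{\mathcal M}=(1+o(1))\int\omega\,d\iota_I-(1+o(1))\int\omega\,d\mu_I+o(1).
\end{equation}

\emph{Step 2: multiplication by $T_J^*$.} Let $\mathsf X_\ell$ and $\mathsf Y_\ell$ be the substitutions $y\mapsto\ell y$ and $y'\mapsto\ell y'$. Multiply \eqref{hecke} by $\ell^{-a-b}\mathsf X_\ell^a\mathsf Y_\ell^b$ and sum over $a,b\geq0$. Split the last term into the sum over $a\geq1$, plus the sum over $b\geq1$, minus the sum over $a,b\geq1$. Doing this at each $\ell\in J$ gives
$$T_J^*\cW_\emptyset=\sum_{I\subseteq J}\ \prod_{\ell\in I}\bigl(1-\ell^{-1}\mathsf X_\ell\mathsf Y_\ell\bigr)\prod_{\ell\in J\setminus I}\bigl(\mathsf X_\ell+S_\ell^{-1}\mathsf Y_\ell\bigr)\,\cW_I.$$
By \eqref{relB} we have $F(\Omega T_J^*\cW_\emptyset(y,y'))=0$. Expand this equation by the last identity, and insert \eqref{approx}.

\emph{Step 3: the limit.} We show by induction on $|J|$ that $\mu_J$ has bounded mass. In the expanded equation the terms with $I\neq J$ are bounded. Since $\omega_1$ is decreasing and $\ell^{-1}=o(1)$, the terms with $I=J$ add up to
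$$-(1+o(1))\int\omega_1\bigl(2\pi(N^{u-x}+N^{u'-1+x})\bigr)\,d\mu_J+O(1).$$
So $\mu_J([0,x]\times[0,1-x])$ is bounded. Finitely many such rectangles cover $\mathcal T$.

A diagonal argument now gives weak limits for all $k$ and $I$ at once. The function $\omega_1(2\pi(N^{u-x}+N^{u'-x'}))$ tends to the characteristic function of $\{u<x,\ u'<x'\}$, uniformly away from the two boundary lines. Hence the expanded equation tends to \eqref{limrel} for all $x\in(0,1)$ outside a countable set. For $x<0$ and for $x>1$ every term of \eqref{limrel} is zero.
\end{proof}

\subsection{Absolute monotonicity}

\begin{prop}\label{bernstein}
The relations \eqref{limrel} imply $\mu_\emptyset=\delta_{(0,0)}$.
\end{prop}

\begin{proof}
All identities between functions are meant almost everywhere. Put $p_I(x)=\sigma_I(u\leq x)$, $p=p_\emptyset$ and $q(x')=\sigma_\emptyset(u'>x')$. The measures are supported on $\mathcal T$, so $F_\emptyset(x,x')=p(x)-q(x')$ whenever $x+x'\geq1-\kappa$. The case $J=\emptyset$ of \eqref{limrel} gives $q(x')=p(1-x')$. Hence
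\begin{equation}\label{split}
F_\emptyset(x,x')=p(x)-p(1-x')\qquad(x+x'\geq1-\kappa).
\end{equation}

We claim that $p=0$. Suppose not, and let $x_0$ be the largest number such that all the $p_I$, for all $k$ and all $I\subseteq J_k$, vanish on $(-\infty,x_0)$.

For $I\neq\emptyset$ the measure $\sigma_I$ has constant sign. So it is supported in $u\geq x_0$, and hence in $u'\leq1-\kappa-x_0$. Since $ks_k=\kappa/10$, we get
$$F_I(x-as_k,\ 1-x-bs_k)=p_I(x-as_k)\qquad(I\neq\emptyset,\ b\leq k,\ x<x_0+9\kappa/10).$$
Let $\tau$ be the shift $\tau f(x)=f(x-s_k)$. In view of \eqref{split}, on the half-line $x<x_0+9\kappa/10$ the relation \eqref{limrel} becomes
$$\sum_{I\subseteq J}(1+\tau)^{|J\setminus I|}p_I=(1+\tau^{-1})^{|J|}p.$$
Induction on $|J|$ and the binomial theorem give
\begin{equation}\label{differences}
p_J=(\tau^{-1}-\tau)^{|J|}p\qquad\text{for }x<x_0+9\kappa/10.
\end{equation}

Put $f=-p$ and $f_k=(1-\tau^2)^kf$. Since $p_{J_k}\leq0$, equation \eqref{differences} shows that $f_k\geq0$ on this half-line. Both $f$ and $f_k$ vanish to the left of $x_0$, so
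$$f(x)=\sum_{i\geq0}\binom{i+k-1}{k-1}f_k(x-2is_k).$$
Let $x<x_0+\kappa/5$. Then only the terms with $i\leq k$ occur. The same values of $f_k$ occur in the sum for $f(x+2\kappa/5)$, with $i$ replaced by $i+2k$, and all terms of that sum are non-negative. For $i\leq k$ we have $\binom{i+3k-1}{k-1}\geq2^{k-1}\binom{i+k-1}{k-1}$. Therefore
$$0\leq f(x)\leq2^{1-k}f(x+2\kappa/5).$$
The function $f$ is bounded and does not depend on $k$. Letting $k\to\infty$ shows that $p=0$ on $x<x_0+\kappa/5$. By \eqref{differences}, all the $p_J$ then vanish on $x<x_0+\kappa/10$. This contradicts the choice of $x_0$.

So $p=0$, and hence $q=0$. The first equality says that $\mu_\emptyset$ has mass one and is supported on $u=0$. The second says that it is supported on $u'=0$.
\end{proof}

Proposition \ref{bernstein} contradicts \eqref{noatom}. This proves Theorem \ref{main}.

\section{Points of low degree}

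It remains to deduce Theorem \ref{main2}.

For $n\geq3$ the curve $Y(n)$ is a fine moduli space, so the lower bound in part 1 is Theorem \ref{main}. For the upper bound take $E\colon y^2=x^3-x$. Over $\Q(i)$ the Galois action on $E[n]$ factors through $(\Z[i]/n)^\times$, and so $[\Q(E[n]):\Q]\leq2n^2$. The statement about degrees over $\Q(\zeta_n)$ follows from $\varphi(n)\leq n$.

For part 2, a point of degree $d$ on $X(n)/B$ lifts to a point of degree at most $d\,|B|$ on $X(n)$.

For part 3, choose a basis $e_1,e_2$ of the adelic Tate module of $E$ such that $e_2/(mk^2)$ is a $K$-rational point. All of $E[m]$ is $K$-rational. The lattice with basis $e_1,e_2/k$ is the Tate module of a curve $E'$ that is isogenous to $E$ over $K$. Modulo $mk$, the Galois group of $K$ fixes $e_2/k$ and acts on $e_1$ by the cyclotomic character. Hence $E'[mk]$ is rational over $K(\zeta_{mk})$. This field has degree at most $k$ over $K$, because $\zeta_m\in K$. Theorem \ref{main} gives $k\,[K:\Q]\gg_\eps(mk)^{2-\eps}$, which implies the claim.

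\begin{thebibliography}{BGK20}

\bibitem[Abr96]{Ab} D.~Abramovich. A linear lower bound on the gonality of modular curves. \emph{Internat. Math. Res. Notices} 1996, 1005--1011.

\bibitem[Bar99]{Ba} F.~Bars. Bielliptic modular curves. \emph{J. Number Theory} 76:154--165, 1999.

\bibitem[BG20]{BG} F.~Bars and J.~Gonz\'alez. Bielliptic modular curves $X_0^*(N)$. \emph{J. Algebra} 559:726--759, 2020.

\bibitem[BGK20]{BGK} F.~Bars, J.~Gonz\'alez and M.~Kamel. Bielliptic quotient modular curves with $N$ square-free. \emph{J. Number Theory} 216:380--402, 2020.

\bibitem[BKS22]{BKS} F.~Bars, M.~Kamel and A.~Schweizer. Bielliptic quotient modular curves of $X_0(N)$. arXiv preprint, August 2022.

\bibitem[Ber29]{Be} S.~Bernstein. Sur les fonctions absolument monotones. \emph{Acta Math.} 52:1--66, 1929.

\bibitem[Elk04]{El} N.~Elkies. On elliptic $K$-curves. In \emph{Modular curves and abelian varieties}, Progr. Math. 224, 81--91. Birkh\"auser, 2004.

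\bibitem[Fre94]{Fr} G.~Frey. Curves with infinitely many points of fixed degree. \emph{Israel J. Math.} 85:79--83, 1994.

\bibitem[GPR87]{GPR} S.~Gelbart, I.~Piatetski-Shapiro and S.~Rallis. \emph{Explicit constructions of automorphic $L$-functions}. Lecture Notes in Math. 1254. Springer, 1987.

\bibitem[GJ72]{GJ} R.~Godement and H.~Jacquet. \emph{Zeta functions of simple algebras}. Lecture Notes in Math. 260. Springer, 1972.

\bibitem[GL16]{GL} E.~Gonz\'alez-Jim\'enez and \'A.~Lozano-Robledo. Elliptic curves with abelian division fields. \emph{Math. Z.} 283:835--859, 2016.

\bibitem[Gro86]{Gr} B.~Gross. Local heights on curves. In \emph{Arithmetic geometry}, 327--339. Springer, 1986.

\bibitem[HS99]{HS} M.~Hindry and J.~Silverman. Sur le nombre de points de torsion rationnels sur une courbe elliptique. \emph{C. R. Acad. Sci. Paris} 329:97--100, 1999.

\bibitem[HT12]{HT} J.-M.~Hwang and W.-K.~To. Injectivity radius and gonality of a compact Riemann surface. \emph{Amer. J. Math.} 134:259--283, 2012.

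\bibitem[Kam92]{Kam} S.~Kamienny. Torsion points on elliptic curves and $q$-coefficients of modular forms. \emph{Invent. Math.} 109:221--229, 1992.

\bibitem[Kat04]{Ka} K.~Kato. $p$-adic Hodge theory and values of zeta functions of modular forms. \emph{Ast\'erisque} 295:117--290, 2004.

\bibitem[KM85]{KM} N.~Katz and B.~Mazur. \emph{Arithmetic moduli of elliptic curves}. Princeton University Press, 1985.

\bibitem[Lan88]{La} S.~Lang. \emph{Introduction to Arakelov theory}. Springer, 1988.

\bibitem[Man69]{Man} Yu.~Manin. The $p$-torsion of elliptic curves is uniformly bounded. \emph{Izv. Akad. Nauk SSSR} 33:459--465, 1969.

\bibitem[Maz77]{Ma} B.~Mazur. Modular curves and the Eisenstein ideal. \emph{Publ. Math. IH\'ES} 47:33--186, 1977.

\bibitem[Mer96]{Me} L.~Merel. Bornes pour la torsion des courbes elliptiques sur les corps de nombres. \emph{Invent. Math.} 124:437--449, 1996.

\bibitem[Mer01]{Me2} L.~Merel. Sur la nature non-cyclotomique des points d'ordre premier des courbes elliptiques. \emph{Duke Math. J.} 110:81--119, 2001.

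\bibitem[MS01]{MS} L.~Merel and W.~Stein. The field generated by the points of small prime order on an elliptic curve. \emph{Internat. Math. Res. Notices} 2001, 1075--1082.

\bibitem[Mum65]{Mu} D.~Mumford. A remark on Mordell's conjecture. \emph{Amer. J. Math.} 87:1007--1016, 1965.

\bibitem[Par99]{Pa1} P.~Parent. Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres. \emph{J. Reine Angew. Math.} 506:85--116, 1999.

\bibitem[Par18]{Pa2} P.~Parent. Heights on squares of modular curves. \emph{Algebra Number Theory} 12:2065--2122, 2018.

\bibitem[Paz19]{Paz} F.~Pazuki. Modular invariants and isogenies. \emph{Int. J. Number Theory} 15:569--584, 2019.

\bibitem[Sel65]{Se} A.~Selberg. On the estimation of Fourier coefficients of modular forms. \emph{Proc. Sympos. Pure Math.} 8:1--15, 1965.

\bibitem[Sil94]{Si} J.~Silverman. \emph{Advanced topics in the arithmetic of elliptic curves}. Springer, 1994.

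\bibitem[Tur26]{Tu} G.~C.~Turcas. On Serre's uniformity question and the Bombieri--Lang conjecture. arXiv:2612.13015, 2026.

\end{thebibliography}
\end{document}
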